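# Braided categories with the fusion rules of a reductive group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the semisimple braided categories over $\mathbb C$ that have the fusion rules of an arbitrary connected reductive group. Each is a twist of a category built from quantum groups, Lie algebras and the superalgebras $\mathfrak{osp}(1|2n)$. A quadratic form on the weight lattice is a complete invariant, and we determine which forms occur. The proof is uniform in the root datum. In particular it settles the cases $F_4$, $E_6$, $E_7$, $E_8$ and $\mathrm{Spin}_N$.

## 1. Introduction

Let $G$ be a connected complex reductive group with character lattice $\Lambda$, root lattice $Q$ and simple roots $\alpha_i$. Put $\lambda_i=\langle\lambda,\alpha_i^\vee\rangle$. Let $\Lambda_+$ and $\Lambda_{++}$ be the sets of weights with all $\lambda_i\ge0$ and all $\lambda_i>0$, respectively. Write $\mu\le\lambda$ if $\lambda-\mu\in\sum_i\mathbb Z_{\ge0}\alpha_i$.

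A *braided category of type $G$* is a $\mathbb C$-linear semisimple braided monoidal category $\mathcal C$ whose simple objects $V_\lambda$ are labelled by $\Lambda_+$, such that $\operatorname{End}V_\lambda=\mathbb C$, $V_0=\mathbf 1$, and tensor products decompose as they do for $G$. We do not assume duals or a ribbon structure. An *equivalence* means a linear braided monoidal equivalence that preserves the labels.

### 1.1 Previous results

The problem of recovering a category from Lie type fusion rules has been solved in the following cases.

- Kazhdan and Wenzl [KW] treated $SL_N$, assuming rigidity but no braiding.
- Tuba and Wenzl [TW] treated ribbon categories for $Sp_N$ and $O_N$. Copeland [Co] treated $SO_N$.
- Etingof and Ostrik [EO] treated $SO_3$, and Copeland and Edie-Michell [CEM] treated $SO_4$, without assuming a braiding.
- Martirosyan and Wenzl [MW2] treated ribbon categories for $G_2$, using their classification [MW1] of cubic representations of the braid group $B_4$.

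These proofs rest on explicit descriptions of the tensor powers of one small object. To my knowledge, the problem was open for $F_4,E_6,E_7,E_8$ and $\mathrm{Spin}_N$ with $N\ge7$, even for ribbon categories.

### 1.2 New results

A *quadratic form* on an abelian group is a function $q$ to $\mathbb C^\times$ such that $q(-\lambda)=q(\lambda)$ and
$$B(\lambda,\mu)=\frac{q(\lambda+\mu)}{q(\lambda)q(\mu)}$$
is a bicharacter. Call a quadratic form on $\Lambda$ *admissible* if, for every $i$:

- **(A1)** $B(\alpha_i,\lambda)=q(\alpha_i)^{\lambda_i}$ for all $\lambda\in\Lambda$;
- **(A2)** if $q(\alpha_i)$ is a root of unity, then $B(\alpha_i,\lambda)=1$ for all $\lambda\in\Lambda$.

For $\lambda\in\Lambda_+$, let $q_{\mathcal C}(\lambda)$ be the scalar by which the braiding $c_{V_\lambda,V_\lambda}$ acts on the summand $V_{2\lambda}$.

**Theorem A.** *Let $G$ be any connected complex reductive group.*

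1. *For every braided category $\mathcal C$ of type $G$, the function $q_{\mathcal C}$ extends uniquely to a quadratic form on $\Lambda$, and this form is admissible.*
2. *The map $\mathcal C\mapsto q_{\mathcal C}$ is a bijection from equivalence classes of braided categories of type $G$ to admissible forms.*
3. *Every such $\mathcal C$ is equivalent to one of the standard categories of Section 2, twisted by a quadratic form on $\Lambda/Q$. In particular, $\mathcal C$ is rigid and admits a ribbon structure.*

**Corollary B.** *Let $G$ be simple and simply connected, with Lie algebra $\mathfrak g$. Every braided category of type $G$ is a twist of $\operatorname{Rep}U_z(\mathfrak g)$, where either $z$ is not a root of unity, or $z=1$ and we mean $\operatorname{Rep}\mathfrak g$. The number $z^2$ is an invariant. For each allowed value of $z^2$, the number of equivalence classes is one for $G_2,F_4,E_8$, three for $E_6$, and four for $E_7$.*

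We do not treat unbraided categories or the truncated fusion rules at roots of unity. Several of the papers above also cover those settings for their particular groups.

### 1.3 Method

One step of the proof adapts the method of [MW1, §3]. There a braid generator is studied on spaces of paths of length two. The eigenvalues of full twists determine the diagonal entries of a rank one eigenprojection, and failures of semisimplicity are read from those entries.

For general $G$ the path spaces are too large for explicit formulas. We move the starting point of the paths to infinity in the dominant chamber. In this limit the path spaces define a fibre functor on which the braiding is triangular (Section 4). The eigenprojection calculation is then used only for $2\times2$ blocks attached to simple roots (Section 5). Finally we construct Chevalley generators acting on the fibre functor (Section 6).

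The limit along highest weight components is modelled on the construction of Kazhdan and Lusztig [KL] for Drinfeld's category; see also [NT]. They work with a known associator. Here the associator is unknown, and a growth estimate supplies the necessary nondegeneracy. The leading coefficient map in Section 6 is the analogue of the expectation value of Etingof and Varchenko [EV]. A general theorem on automatic rigidity was proved by Etingof and Penneys [EP]; we do not use it.

### 1.4 Classical facts

For $X\in\mathcal C$, consider the $G$-module with the same simple multiplicities as $X$. Let $n(X)$ be its dimension and $n_\mu(X)$ the dimension of its $\mu$-weight space. We use three standard facts.

- **(F1)** $V_{\lambda+\nu}$ occurs once in $V_\lambda\otimes V_\nu$. All other summands $V_\kappa$ have $\kappa<\lambda+\nu$.
- **(F2)** $\dim\operatorname{Hom}(V_{\lambda+\mu},X\otimes V_\lambda)\le n_\mu(X)$.
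- **(F3)** $n_\mu(V_\lambda)=0$ unless $\mu\le\lambda$. The multiplicity $n_{\lambda-k\alpha_i}(V_\lambda)$ is $1$ for $0\le k\le\lambda_i$ and is $0$ for $k>\lambda_i$.

For each $i$ there is $\sigma\in\Lambda_+$ with $\sigma_i=0$ and $\sigma_j>0$ for all $j\ne i$. Hence every weight in $\ker\alpha_i^\vee$ is a difference of two dominant weights in $\ker\alpha_i^\vee$.

## 2. The standard categories

Let $s$ run over the connected components of the Dynkin diagram. Let $\mathfrak g_s$ be the corresponding simple Lie algebra, and let $\lambda^s$ be the restriction of $\lambda$ to its Cartan subalgebra. Normalize the invariant form so that short roots have square length $2$, and put $d_i=(\alpha_i,\alpha_i)/2$. In simply laced type, all roots count as short.

For each $s$, choose a braided category $\mathcal S_s$ and a bicharacter $b_s$ on $\Lambda$ of one of the following three kinds. We also define functions $h_i$ on $\Lambda$ for $i\in s$.

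**Quantum.** Choose $\hbar\in\mathbb C$ such that $z=e^\hbar$ is not a root of unity. Let $\mathcal S_s$ be the category of finite-dimensional type 1 modules over $U_z(\mathfrak g_s)$. Put
$$b_s(\mu,\eta)=e^{\hbar(\mu^s,\eta^s)},\qquad h_i(\mu)=\frac{z^{d_i\mu_i}-z^{-d_i\mu_i}}{z^{d_i}-z^{-d_i}}.$$
We use generators with $\Delta E_i=E_i\otimes K_i^{-1}+1\otimes E_i$ and $\Delta F_i=F_i\otimes1+K_i\otimes F_i$. The braiding is given by the $R$-matrix with diagonal part $b_s$ whose other terms lower the weight of the first factor.

**Classical.** Let $\mathcal S_s=\operatorname{Rep}\mathfrak g_s$, with the usual generators $E_i,F_i$. Put $b_s=1$ and $h_i(\mu)=\mu_i$.

**Orthosymplectic.** This choice is allowed only if, for some $i\in s$, the integer $\lambda_i$ is even for all $\lambda\in\Lambda$. The Cartan matrix then shows that $s$ has type $B_n$ with $n\ge1$, and that $\alpha_i=\alpha_n$ is its short simple root. Every $\mu^s$ then lies in the root lattice. Let $|\mu|$ be the coefficient of $\alpha_n$ in $\mu^s$.

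Let $\mathcal S_s$ be the category of finite-dimensional $\mathfrak{osp}(1|2n)$-modules whose $\mu$-weight space has parity $|\mu|$, with the signed flip as braiding. Put
$$b_s(\mu,\eta)=(-1)^{|\mu||\eta|},\qquad h_i(\mu)=b_s(\alpha_i,\mu)\,\mu_i .$$
Take Chevalley generators with $E_nF_n+F_nE_n=\alpha_n^\vee$, and then replace $E_n$ by $PE_n$, where $P$ is the parity operator.

In all three cases $\mathcal S_s$ is a semisimple ribbon category. Its simple objects $L_s(\lambda^s)$ are highest weight modules with the Weyl characters of $\mathfrak g_s$. For the quantum case see [Ja, Chs. 5–7] and [APW]. For the orthosymplectic case, where the highest weights are the dominant weights in the root lattice, see [DH] and [RS].

The *standard category* $\mathcal S$ attached to these choices is the full subcategory of $\operatorname{Vec}_{\Lambda/Q}\boxtimes(\boxtimes_s\mathcal S_s)$ consisting of sums of the objects
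$$L(\lambda)=\delta_{\lambda+Q}\boxtimes\big(\boxtimes_sL_s(\lambda^s)\big),\qquad\lambda\in\Lambda_+.$$
It is a braided category of type $G$. With $b=\prod_sb_s$ we have $q_{\mathcal S}(\lambda)=b(\lambda,\lambda)$.

The objects of $\mathcal S$ are $\Lambda$-graded spaces with operators $E_i,F_i$ of degrees $\alpha_i,-\alpha_i$. Its morphisms are the graded linear maps that commute with these operators. For $x\in X_\mu$ and $y\in Y_\eta$ we have
$$E_i(x\otimes y)=b(\alpha_i,\eta)^{-1}E_ix\otimes y+x\otimes E_iy,\tag{2.1}$$
$$F_i(x\otimes y)=F_ix\otimes y+b(\mu,\alpha_i)\,x\otimes F_iy,\tag{2.2}$$
$$(E_iF_j-F_jE_i)x=\delta_{ij}h_i(\mu)x,\tag{2.3}$$
$$c(x\otimes y)\in b(\mu,\eta)\,y\otimes x+Y\otimes X_{<\mu}.\tag{2.4}$$
Here $X_{<\mu}=\bigoplus_{\mu'<\mu}X_{\mu'}$.

**Twists.** By (F1), every category $\mathcal C$ of type $G$ is graded by $\Lambda/Q$. Every quadratic form $\chi$ on $\Lambda/Q$ is the trace of an abelian 3-cocycle (Eilenberg–Mac Lane; see [JS, §3]). Multiplying the associator and braiding of $\mathcal C$ by such a cocycle gives the *twist* $\mathcal C^\chi$. It has type $G$, and $q_{\mathcal C^\chi}=\chi q_{\mathcal C}$. Twisting by the inverse cocycle undoes the operation.

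**Lemma 2.1.** *Every admissible form equals $\chi q_{\mathcal S}$ for some standard category $\mathcal S$ and some quadratic form $\chi$ on $\Lambda/Q$.*

*Proof.* Put $p_i=q(\alpha_i)$. Computing $B(\alpha_i,\alpha_j)$ in two ways by (A1) gives $p_j=p_i^{d_j/d_i}$ for adjacent nodes with $d_j\ge d_i$. So on a component $s$ we have $p_i=p^{d_i}$, where $p$ is the common value of $q$ on the short simple roots of $s$.

If $p$ is not a root of unity, make the quantum choice with $e^{2\hbar}=p$. Otherwise (A2) gives $B(\alpha_i,\cdot)=1$ for all $i\in s$, and (A1) gives $p^2=1$. If $p=1$, make the classical choice. If $p=-1$, then (A1) shows that $\lambda_i$ is always even when $\alpha_i$ is short, and we make the orthosymplectic choice.

In every case $q_{\mathcal S}$ and $q$ agree on each $\alpha_i$ and have the same characters $B(\alpha_i,\cdot)$. Hence $\chi=q/q_{\mathcal S}$ satisfies $\chi(\lambda+\alpha_i)=\chi(\lambda)$ and descends to $\Lambda/Q$. ∎

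## 3. Highest weight components

From now on $\mathcal C$ is a braided category of type $G$. We may assume that it is strict.

**Lemma 3.1.** *There are nonzero morphisms $m_{\lambda,\nu}:V_\lambda\otimes V_\nu\to V_{\lambda+\nu}$ and a bicharacter $b$ on $\Lambda$ such that*
$$m_{0,\lambda}=m_{\lambda,0}=\mathrm{id},\qquad m(m\otimes1)=m(1\otimes m),\qquad m_{\nu,\lambda}\,c=b(\lambda,\nu)\,m_{\lambda,\nu}.$$
*The function $\lambda\mapsto b(\lambda,\lambda)$ is the unique quadratic form extending $q_{\mathcal C}$. One can arrange that $b$ is any prescribed bicharacter with this diagonal.*

*Proof.* Choose nonzero maps $m$ satisfying the first condition. By (F1) there are nonzero scalars with
$$m(m\otimes1)=\omega(\lambda,\mu,\nu)\,m(1\otimes m)$$
on $V_\lambda\otimes V_\mu\otimes V_\nu$, and with $m_{\nu,\lambda}c=b(\lambda,\nu)m_{\lambda,\nu}$. The function $\omega$ is a normalized 3-cocycle on the monoid $\Lambda_+$. The hexagon identity for $c_{V_\lambda,V_\mu\otimes V_\nu}$ gives
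$$\frac{\omega(\lambda,\mu,\nu)\,\omega(\mu,\nu,\lambda)}{\omega(\mu,\lambda,\nu)}=\frac{b(\lambda,\mu+\nu)}{b(\lambda,\mu)\,b(\lambda,\nu)}.$$
The right side is symmetric in $\mu,\nu$. Therefore the alternation $\prod_{\pi\in S_3}(\omega\circ\pi)^{\operatorname{sgn}\pi}$ equals $1$.

Since $\Lambda=\Lambda_+-\Lambda_+$, restriction $H^3(\Lambda,\mathbb C^\times)\to H^3(\Lambda_+,\mathbb C^\times)$ is an isomorphism [CE, Ch. X, Prop. 4.1]. Alternation kills coboundaries and identifies $H^3(\Lambda,\mathbb C^\times)$ with $\operatorname{Hom}(\bigwedge^3\Lambda,\mathbb C^\times)$. So $\omega$ is a coboundary, and after rescaling $m$ we have $\omega=1$.

The two hexagon identities now say that $b$ is bimultiplicative, so it extends to $\Lambda$. By definition $b(\lambda,\lambda)=q_{\mathcal C}(\lambda)$ on $\Lambda_+$. A quadratic form is determined by its restriction to $\Lambda_+$.

Finally, rescaling $m$ by a bicharacter $\gamma$ preserves associativity and multiplies $b(\lambda,\nu)$ by $\gamma(\nu,\lambda)/\gamma(\lambda,\nu)$. Every bicharacter on a lattice with trivial diagonal has this form. ∎

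Fix such $m$ and $b$. Let $\iota_{\lambda,\nu}:V_{\lambda+\nu}\to V_\lambda\otimes V_\nu$ be the unique morphism with $m\iota=\mathrm{id}$. By (F1),
$$(\iota\otimes1)\iota=(1\otimes\iota)\iota,\qquad c\,\iota_{\lambda,\nu}=b(\lambda,\nu)\,\iota_{\nu,\lambda}.$$

**Lemma 3.2 (growth).** *Let $d$ be a function from objects of $\mathcal C$ to nonnegative integers that is invariant under isomorphism and additive on direct sums. Suppose $d(V_\lambda)\ge1$ for all $\lambda$, and $d(X\otimes Y)\le d(X)d(Y)$ for all $X,Y$. Then $d(X)\ge n(X)$.*

*Proof.* The highest weights occurring in $X^{\otimes k}$ have size $O(k)$. By Weyl's dimension formula, each simple summand $V$ of $X^{\otimes k}$ has $n(V)\le Ck^N$, with $C,N$ independent of $k$. So there are at least $n(X)^k/(Ck^N)$ summands, and
$$d(X)^k\ge d(X^{\otimes k})\ge \frac{n(X)^k}{Ck^N}.$$
Take $k$-th roots and let $k\to\infty$. ∎

## 4. The limit of the path spaces

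A *weight functor* for $(\mathcal C,m,b)$ is a linear strong monoidal functor $\Phi$ from $\mathcal C$ to finite-dimensional $\Lambda$-graded spaces, together with nonzero vectors $v_\lambda\in\Phi(V_\lambda)_\lambda$, such that:

- **(W1)** $\dim\Phi(X)_\mu=n_\mu(X)$;
- **(W2)** $\iota(v_{\lambda+\nu})=v_\lambda\otimes v_\nu$;
- **(W3)** $c(x\otimes y)\in b(\mu,\eta)\,y\otimes x+\Phi(Y)\otimes\Phi(X)_{<\mu}$ for $x\in\Phi(X)_\mu$ and $y\in\Phi(Y)_\eta$.

Here and below we identify $\Phi(X\otimes Y)$ with $\Phi(X)\otimes\Phi(Y)$, and we let morphisms act through $\Phi$.

**Proposition 4.1.** *A weight functor exists.*

*Proof.* **Step 1: the functor.** For $\lambda\in\Lambda_+$ and $\mu\in\Lambda$, put
$$H_\lambda^\mu(X)=\operatorname{Hom}(V_{\lambda+\mu},X\otimes V_\lambda),$$
understood as $0$ if $\lambda+\mu$ is not dominant. This is the space of paths of length one from $\lambda$ to $\lambda+\mu$. We call $\mu$ the degree of its elements.

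For $f\in H_\lambda^\mu(X)$ and $g\in H_\kappa^\eta(Y)$, define
$$f*g=(1_{X\otimes Y}\otimes m_{\lambda,\kappa})(1_X\otimes c_{V_\lambda,Y}\otimes1)(f\otimes g)\,\iota_{\lambda+\mu,\kappa+\eta}\ \in H_{\lambda+\kappa}^{\mu+\eta}(X\otimes Y).$$
This product is natural in $X$ and $Y$. It is also associative. Indeed, by naturality of $c$, either bracketing of a triple product applies $(\iota\otimes1)\iota$, then the three morphisms, then the braid moving the three $V$-factors to the right, and finally $m(m\otimes1)$.

Let $u_\nu=\mathrm{id}_{V_\nu}\in H_\nu^0(\mathbf 1)$. Then $u_\nu*u_{\nu'}=u_{\nu+\nu'}$, and $u_0$ is a unit for $*$. Put
$$t_\nu f=f*u_\nu=(1\otimes m)(f\otimes1)\iota .$$
Naturality and the hexagon identity give
$$(g\otimes1)\,c_{V_\nu,V_{\kappa+\eta}}=(1\otimes c_{V_\nu,V_\kappa})(c_{V_\nu,Y}\otimes1)(1\otimes g).$$
Compose with $1\otimes m$ on the left and $\iota$ on the right. This gives $b(\nu,\kappa+\eta)\,g*u_\nu=b(\nu,\kappa)\,u_\nu*g$, that is,
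$$u_\nu*g=b(\nu,\eta)\,t_\nu g.\tag{4.1}$$

Define $\Psi(X)_\mu=\varinjlim_\lambda H_\lambda^\mu(X)$, the directed limit along the maps $t_\nu$. Put $\Psi(X)=\bigoplus_\mu\Psi(X)_\mu$, and write $[f]$ for the class of $f$. Then $\Psi(\mathbf 1)=\mathbb C$, and (F2) gives
$$\dim\Psi(X)_\mu\le n_\mu(X).\tag{4.2}$$
By (4.1), the formula
$$J([f]\otimes[g])=b(\lambda,\eta)^{-1}[f*g]$$
gives a well-defined natural map $J:\Psi(X)\otimes\Psi(Y)\to\Psi(X\otimes Y)$. It is associative and unital, because $*$ is and because $b$ is a bicharacter.

Let $v_\lambda$ be the class of $\mathrm{id}\in H_0^\lambda(V_\lambda)$. It is nonzero, since $t_\nu(\mathrm{id})=\iota_{\lambda,\nu}\ne0$ for all $\nu$. The definitions give $J(v_\lambda\otimes v_\nu)=\Psi(\iota)v_{\lambda+\nu}$, which is (W2).

**Step 2: paths of length two.** For $g\in H_\kappa^\eta(Y)$ and $f\in H_{\kappa+\eta}^\mu(X)$, define the concatenation
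$$f\diamond g=(1_X\otimes g)f\in H_\kappa^{\mu+\eta}(X\otimes Y).$$
Decomposing $Y\otimes V_\kappa$ into simple objects shows that the classes $[f\diamond g]$ span $\Psi(X\otimes Y)$. Let $P_{<\eta}(X,Y)$ be the span of those classes $[f'\diamond g']$ in which $g'$ has degree $<\eta$.

Suppose we have morphisms
$$\varphi:V_\tau\to X\otimes V_\sigma\otimes V_{\sigma'},\qquad\psi:V_\sigma\otimes V_{\sigma'}\to Y\otimes V_{\sigma+\sigma'-\eta}.$$
By (F1), the endomorphism $1-\iota m$ of $V_\sigma\otimes V_{\sigma'}$ factors through a sum of simple objects with labels $<\sigma+\sigma'$. Hence
$$[(1\otimes\psi)\varphi]\equiv\big[((1\otimes m)\varphi)\diamond(\psi\iota)\big]\pmod{P_{<\eta}(X,Y)}.\tag{4.3}$$

We apply (4.3) three times, with nonzero $f\in H_\lambda^\mu(X)$ and $g\in H_\kappa^\eta(Y)$.

First, $f*g=(1\otimes\psi)\varphi$ for $\varphi=(f\otimes1)\iota$ and $\psi=(1\otimes m)(c_{V_\lambda,Y}\otimes1)(1\otimes g)$. Here $(1\otimes m)\varphi=t_{\kappa+\eta}f$ and $\psi\iota=u_\lambda*g$. By (4.1),
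$$J([f]\otimes[g])\equiv[t_{\kappa+\eta}f\diamond t_\lambda g]\pmod{P_{<\eta}(X,Y)}.\tag{4.4}$$

Second, suppose $\lambda=\kappa+\eta$. Then $t_\lambda(f\diamond g)=(1\otimes\psi)\varphi$ for $\varphi=(f\otimes1)\iota$ and $\psi=(1\otimes m)(g\otimes1)$. So $[f\diamond g]\equiv[t_\lambda f\diamond t_\lambda g]$. Comparing with (4.4) gives
$$[f\diamond g]\equiv J([f]\otimes[g])\pmod{P_{<\eta}(X,Y)}.\tag{4.5}$$

Third, let $\lambda,\kappa$ be arbitrary again. Naturality of $c_{-,Y}$ with respect to $f$ gives $(c_{X,Y}\otimes1)(f*g)=(1_Y\otimes\psi)\varphi$, where
$$\varphi=(c_{V_{\lambda+\mu},Y}\otimes1)(1\otimes g)\iota,\qquad\psi=(1_X\otimes m)(f\otimes1).$$
Here $(1\otimes m)\varphi=u_{\lambda+\mu}*g=b(\lambda+\mu,\eta)\,t_{\lambda+\mu}g$ and $\psi\iota=t_\kappa f$. Apply (4.3) and (4.4) with the roles of $X$ and $Y$ exchanged. The result is
$$\Psi(c_{X,Y})J([f]\otimes[g])\equiv b(\mu,\eta)\,J([g]\otimes[f])\pmod{P_{<\mu}(Y,X)}.\tag{4.6}$$

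**Step 3: nondegeneracy.** By (F2), only finitely many degrees $\eta$ occur for a given $Y$. Induction on $\eta$ in (4.5) shows that $[f\diamond g]\in J(\Psi(X)\otimes\Psi(Y)_{\le\eta})$. Therefore $J$ is surjective, and
$$P_{<\eta}(X,Y)\subseteq J\big(\Psi(X)\otimes\Psi(Y)_{<\eta}\big).\tag{4.7}$$

Since $J$ is surjective and $v_\lambda\ne0$, Lemma 3.2 applies to $d(X)=\dim\Psi(X)$. It forces equality in (4.2), which is (W1). The source and target of $J$ now have the same dimension, so $J$ is an isomorphism. Finally, (4.6) and (4.7) give (W3). ∎

## 5. The full twist on small blocks

**Proposition 5.1.** *The form $q=q_{\mathcal C}$ is admissible.*

*Proof.* Fix a weight functor $\Phi$ and a simple root $\alpha=\alpha_i$, and put $p=q(\alpha)$. Note that $B(\lambda,\nu)=b(\lambda,\nu)b(\nu,\lambda)$. For $\lambda\in\Lambda_+$ with $\lambda_i>0$, let $w_\lambda$ span $\Phi(V_\lambda)_{\lambda-\alpha}$.

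For $\lambda,\nu\in\Lambda_+$, let $T=c_{V_\nu,V_\lambda}c_{V_\lambda,V_\nu}$ be the full twist. It acts on the summand $V_{\lambda+\nu}$ by $B(\lambda,\nu)$. Let $W$ be the weight space of weight $\lambda+\nu-\alpha$ in $\Phi(V_\lambda\otimes V_\nu)$.

*Blocks of size one.* Suppose $\lambda_i=0<\nu_i$. By (F3), $W$ is spanned by $v_\lambda\otimes w_\nu$ and lies in the summand $V_{\lambda+\nu}$. By (W3), $T$ acts on it by $B(\lambda,\nu-\alpha)$. Hence $B(\alpha,\lambda)=1$. It follows that $B(\alpha,\cdot)$ is trivial on $\ker\alpha^\vee$.

If $\alpha^\vee(\Lambda)=2\mathbb Z$, then (A1) follows from $B(\alpha,\alpha)=p^2$. Otherwise choose a dominant $\lambda$ with $\lambda_i=1$. The weight space of weight $2\lambda-2\alpha$ in $\Phi(V_\lambda\otimes V_\lambda)$ is spanned by $w_\lambda\otimes w_\lambda$ and lies in $V_{2\lambda}$. Computing $c$ on it in two ways gives $q(\lambda-\alpha)=q(\lambda)$. Thus $B(\alpha,\lambda)=p$, and (A1) follows again.

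*Blocks of size two.* Suppose $\lambda_i,\nu_i>0$. Then $W$ has the basis $w_\lambda\otimes v_\nu,\ v_\lambda\otimes w_\nu$. By (W3), for some scalar $r$,
$$c(w_\lambda\otimes v_\nu)=b(\lambda-\alpha,\nu)\,v_\nu\otimes w_\lambda,$$
$$c(v_\lambda\otimes w_\nu)=b(\lambda,\nu-\alpha)\,w_\nu\otimes v_\lambda+r\,v_\nu\otimes w_\lambda.$$
Formulas of the same shape hold with $\lambda$ and $\nu$ exchanged. So the operator $T'=B(\lambda,\nu)^{-1}T|_W$ has determinant $p^{-\lambda_i-\nu_i}$, and its diagonal entry at $w_\lambda\otimes v_\nu$ is $p^{-\nu_i}$.

Only summands $V_{\lambda+\nu}$ and $V_{\lambda+\nu-\alpha}$ can contribute to $W$. The first contributes one line, so the second occurs exactly once. The full twist is scalar on each of them. Therefore
$$T'=\Pi+p^{-\lambda_i-\nu_i}(1-\Pi),$$
where $\Pi$ is the rank one projection of $W$ onto the first line. The diagonal entry $\delta$ of $\Pi$ at $w_\lambda\otimes v_\nu$ thus satisfies
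$$(p^{\lambda_i+\nu_i}-1)\,\delta=p^{\lambda_i}-1.$$

Suppose $p^N=1$ for some $N\ge2$. Take any $\lambda\in\Lambda_{++}$ and $\nu=(N-1)\lambda$. The last equation gives $B(\alpha,\lambda)=p^{\lambda_i}=1$. Since $\Lambda_{++}$ generates $\Lambda$, this proves (A2). ∎

## 6. Chevalley generators

Let $\Phi$ be any weight functor. We allow $\Phi\ne\Psi$ because we will also apply the next result to the opposite category.

For $f\in H_\lambda^\mu(X)$, let $\ell(f)\otimes v_\lambda$ be the component of $f(v_{\lambda+\mu})$ in $\Phi(X)_\mu\otimes\Phi(V_\lambda)_\lambda$.

**Proposition 6.1.**

1. *The map $\ell$ induces an isomorphism $\Psi\to\Phi$.*
2. *For each $i$ there is a natural endomorphism $E_i$ of $\Phi$, of degree $\alpha_i$, that satisfies (2.1). It is nonzero on $\Phi(V_\lambda)_{\lambda-\alpha_i}$ for every $\lambda\in\Lambda_{++}$.*

*Proof.* Write $xy=m(x\otimes y)$ for $x\in\Phi(V_\lambda)$ and $y\in\Phi(V_\nu)$. This product is associative, and $v_\lambda v_\nu=v_{\lambda+\nu}$. By (W2),
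$$(t_\nu f)(v_{\lambda+\mu+\nu})=(1\otimes m)\big(f(v_{\lambda+\mu})\otimes v_\nu\big).\tag{6.1}$$

(1) By (6.1), $\ell(t_\nu f)=\ell(f)$. So $\ell$ induces a natural map $\Psi\to\Phi$. By (W3), $c_{V_\lambda,Y}$ never raises the weight of the $V_\lambda$-factor. Hence, for $g\in H^\eta_\kappa(Y)$,
$$\ell(f*g)=b(\lambda,\eta)\,\ell(f)\otimes\ell(g).$$
Thus $\ell J=\ell\otimes\ell$, and $d(X)=\operatorname{rank}\ell_X$ is additive and multiplicative. Also $\ell$ sends $\mathrm{id}\in H_0^\lambda(V_\lambda)$ to $v_\lambda\neq0$. By Lemma 3.2, $\ell$ is surjective. By (W1), it is an isomorphism.

(2) Put $\alpha=\alpha_i$. Let $\lambda\in\Lambda_{++}$, and let $w$ span $\Phi(V_\lambda)_{\lambda-\alpha}$. By (W3), $c(w\otimes v_\nu)=b(\lambda-\alpha,\nu)\,v_\nu\otimes w$. Applying $m$ gives
$$v_\nu w=b(\alpha,\nu)\,wv_\nu.\tag{6.2}$$

We claim that $wv_\nu\ne0$ for all $\nu\in\Lambda_+$. Since $m$ is surjective, $wv_\lambda$ and $v_\lambda w$ span the line $\Phi(V_{2\lambda})_{2\lambda-\alpha}$. By (6.2), $wv_\lambda\ne0$. Iterating gives $wv_{(2^k-1)\lambda}\ne0$ for all $k$. For large $k$ the weight $(2^k-1)\lambda-\nu$ is dominant, so associativity proves the claim.

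The lines $\Phi(V_\lambda)_{\lambda-\alpha}$, for $\lambda\in\Lambda_{++}$, therefore form a directed system of isomorphisms. Choose basis vectors $w_\lambda$ with $w_\lambda v_\nu=w_{\lambda+\nu}$.

For $\lambda\in\Lambda_{++}$ and $f\in H_\lambda^\mu(X)$, define $\ell'(f)\in\Phi(X)_{\mu+\alpha}$ by
$$f(v_{\lambda+\mu})=\ell(f)\otimes v_\lambda+\ell'(f)\otimes w_\lambda+\cdots.$$
The dots denote terms whose $V_\lambda$-factor has weight other than $\lambda$ and $\lambda-\alpha$. By (6.1), $\ell'(t_\nu f)=\ell'(f)$. Since $\Lambda_{++}$ is cofinal, $\ell'$ induces a natural map $\Psi\to\Phi$ of degree $\alpha$. Put $E_i=\ell'\ell^{-1}$.

To prove (2.1), take $f\in H_\lambda^\mu(X)$ and $g\in H_\kappa^\eta(Y)$ with $\lambda,\kappa\in\Lambda_{++}$. Put $x=\ell(f)$, $x'=\ell'(f)$, $y=\ell(g)$ and $y'=\ell'(g)$. By (W3) there is a linear operator $M_\lambda$ on $\Phi(Y)$ such that
$$c(v_\lambda\otimes y)=b(\lambda,\eta)\,y\otimes v_\lambda+M_\lambda y\otimes w_\lambda+\cdots,$$
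$$c(w_\lambda\otimes y)=b(\lambda-\alpha,\eta)\,y\otimes w_\lambda+\cdots.$$
None of the omitted terms contributes to $\ell'(f*g)$, because $\alpha$ is simple and $c$ never raises the weight of the $V_\lambda$-factor. Using (6.2), we obtain
$$\ell'(f*g)=b(\lambda-\alpha,\eta)\,x'\otimes y+x\otimes y'',\qquad y''=M_\lambda y+b(\lambda,\eta+\alpha)\,b(\alpha,\lambda)\,y'.$$

The vector $y''$ depends only on $\lambda$ and $g$. So we may compute it with $f=u_\lambda$, for which $x=1$ and $x'=0$. By (4.1), this gives $y''=\ell'(u_\lambda*g)=b(\lambda,\eta)\,y'$. Therefore
$$\ell'J([f]\otimes[g])=b(\alpha,\eta)^{-1}x'\otimes y+x\otimes y',$$
which is (2.1).

Finally, let $\lambda\in\Lambda_{++}$. By (1), choose $\kappa\in\Lambda_{++}$ and $f\in H_\kappa^{\lambda-\alpha}(V_\lambda)$ with $\ell(f)=w_\lambda$. For weight reasons,
$$f(v_{\lambda+\kappa-\alpha})=w_\lambda\otimes v_\kappa+E_iw_\lambda\otimes w_\kappa.$$
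The morphism $mf:V_{\lambda+\kappa-\alpha}\to V_{\lambda+\kappa}$ is zero. So $w_{\lambda+\kappa}+(E_iw_\lambda)w_\kappa=0$, and hence $E_iw_\lambda\ne0$. ∎

**Proposition 6.2.** *For each $i$ there is a natural endomorphism $F_i$ of $\Phi$, of degree $-\alpha_i$, that satisfies (2.2). It has $F_iv_\lambda\ne0$ for every $\lambda\in\Lambda_{++}$.*

*Proof.* Give the opposite category $\mathcal C^{\rm op}$ the same tensor product and the braiding $c^{\rm op}_{X,Y}=c_{Y,X}$. It has type $G$. The maps $m^{\rm op}=\iota$ satisfy Lemma 3.1 with $b^{\rm op}(\mu,\eta)=b(\eta,\mu)$.

Put $\Phi^*(X)=\Phi(X)^*$, with $(\Phi(X)_\mu)^*$ in degree $\mu$, and use the vectors $v_\lambda^*$ dual to $v_\lambda$. This is a weight functor for $\mathcal C^{\rm op}$. Conditions (W1) and (W2) are immediate. For (W3), the off-diagonal terms of $c_{Y,X}$ lower the weight in $Y$ and hence raise it in $X$. So the off-diagonal terms of its transpose lower the weight in $X$.

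Apply Proposition 6.1 to $\Phi^*$ and transpose the resulting operator. We get a natural endomorphism $F_i'$ of $\Phi$ of degree $-\alpha_i$, with $F_i'v_\lambda\ne0$ for $\lambda\in\Lambda_{++}$, and with
$$F_i'(x\otimes y)=b(\eta,\alpha_i)^{-1}F_i'x\otimes y+x\otimes F_i'y.$$
Define $F_ix=b(\mu,\alpha_i)F_i'x$ for $x$ of degree $\mu$. Then (2.2) holds. ∎

**Proposition 6.3.** *Suppose $b$ is the bicharacter of a standard category. After rescaling each $F_i$ by a nonzero constant, (2.3) holds on $\Phi$.*

*Proof.* Let $D=E_iF_j-F_jE_i$. Expand $D(x\otimes y)$ using (2.1) and (2.2). The terms $F_jx\otimes E_iy$ cancel. So do the terms $E_ix\otimes F_jy$, since both have coefficient $b(\mu,\alpha_j)\,b(\alpha_i,\alpha_j)\,b(\alpha_i,\eta)^{-1}$. What remains is
$$D(x\otimes y)=b(\alpha_i,\eta)^{-1}Dx\otimes y+b(\mu,\alpha_j)\,x\otimes Dy.\tag{6.3}$$

Suppose first that $i=j$, and write $Dv_\lambda=h(\lambda)v_\lambda$. Since $E_iv_\lambda=0$, we have $Dv_\lambda=E_iF_iv_\lambda$. So $h(\lambda)=0$ if $\lambda_i=0$, and $h(\lambda)\ne0$ for $\lambda\in\Lambda_{++}$ by Propositions 6.1 and 6.2. From (W2) and (6.3),
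$$h(\lambda+\nu)=b(\alpha_i,\nu)^{-1}h(\lambda)+b(\lambda,\alpha_i)\,h(\nu).\tag{6.4}$$
In each of the three cases of Section 2, $h_i$ satisfies (6.4) on all of $\Lambda$, and it vanishes exactly on $\ker\alpha_i^\vee$.

Choose $\tau\in\Lambda_{++}$ such that $\tau_i$ generates $\alpha_i^\vee(\Lambda)$. Rescale $F_i$ so that $h(\tau)=h_i(\tau)$, and let $Z=\{\lambda\in\Lambda_+:h(\lambda)=h_i(\lambda)\}$. The set $Z$ contains $\tau$ and all dominant weights in $\ker\alpha_i^\vee$. By (6.4), if two of the dominant weights $\lambda,\nu,\lambda+\nu$ lie in $Z$, then so does the third. Every dominant $\lambda$ satisfies $\lambda+\sigma=k\tau+\sigma'$ for some $k\ge0$ and some dominant $\sigma,\sigma'\in\ker\alpha_i^\vee$. Hence $Z=\Lambda_+$.

Now let $i,j$ be arbitrary. Put $D'=D-\delta_{ij}h_i$, where $h_i$ acts in degree $\mu$ by $h_i(\mu)$. Then $D'$ is natural and satisfies (6.3). On each $\Phi(V_\lambda)$ it kills $v_\lambda$, and its image has no component of weight $\lambda$. For $i=j$ this was just proved. For $i\ne j$ it holds because neither of $\lambda\pm(\alpha_i-\alpha_j)$ is $\le\lambda$.

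Let $x\in\Phi(X)_\mu$. By Proposition 6.1(1), $x=\ell(f)$ for some $f\in H_\lambda^\mu(X)$. Naturality gives
$$D'f(v_{\lambda+\mu})=f(D'v_{\lambda+\mu})=0.$$
By (6.3), the component of the left side in $\Phi(X)\otimes v_\lambda$ is $b(\alpha_i,\lambda)^{-1}D'x\otimes v_\lambda$. Hence $D'x=0$. ∎

## 7. Proof of the classification

**Proposition 7.1.** *If $q_{\mathcal C}=q_{\mathcal S}$ for a standard category $\mathcal S$, then $\mathcal C$ is equivalent to $\mathcal S$.*

*Proof.* By Lemma 3.1 we may take $b$ to be the bicharacter of $\mathcal S$. Let $\Phi$ be a weight functor, equipped with the operators of Section 6.

By a *module* we mean a finite-dimensional $\Lambda$-graded space with operators $E_i,F_i$ of degrees $\alpha_i,-\alpha_i$ satisfying (2.3). Submodules are graded, and no Serre relations are imposed. Each $\Phi(X)$ is a module, and $\mathcal S$ is a full subcategory of the category of modules.

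Suppose a vector of degree $\lambda$ is killed by all $E_i$. By (2.3), the submodule it generates is spanned by its images under words in the $F_i$. So that submodule has dimension at most one in degree $\lambda$.

It follows that two simple modules $M,M'$ generated by such vectors $v,v'$ of the same degree are isomorphic. Indeed, the submodule of $M\oplus M'$ generated by $(v,v')$ contains neither $(v,0)$ nor $(0,v')$. It therefore meets both summands trivially and projects isomorphically onto each.

Consequently, the submodule of $\Phi(V_\lambda)$ generated by $v_\lambda$ has $L(\lambda)$ as a quotient. By (W1), $\dim\Phi(V_\lambda)=\dim L(\lambda)$. Thus $\Phi(V_\lambda)\cong L(\lambda)$.

So $\Phi$ is a linear functor $\mathcal C\to\mathcal S$ between semisimple categories that matches their simple objects. It is therefore an equivalence of linear categories. It is monoidal because (2.1) and (2.2) hold on both sides.

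It remains to compare the two braidings on $\Phi(X)\otimes\Phi(V_\lambda)$. Both are module maps. By (W3) and (2.4), both send $x\otimes v_\lambda$ to $b(\mu,\lambda)\,v_\lambda\otimes x$ for $x$ of degree $\mu$, since a correction term would need a weight $>\lambda$ in $V_\lambda$. By (2.2) and induction on the length of a word in the $F_i$, the vectors $x\otimes v_\lambda$ generate the whole module. Hence the braidings agree. ∎

*Proof of Theorem A.* Part (1) is Lemma 3.1 together with Proposition 5.1.

Let $q$ be admissible, and write $q=\chi q_{\mathcal S}$ by Lemma 2.1. The category $\mathcal S^\chi$ has invariant $q$, so every admissible form occurs. If $q_{\mathcal C}=q$, then $\mathcal C^{\chi^{-1}}$ has invariant $q_{\mathcal S}$. By Proposition 7.1 it is equivalent to $\mathcal S$, and twisting back gives $\mathcal C\simeq\mathcal S^\chi$. Since equivalences preserve $q_{\mathcal C}$, this proves (2) and the first assertion of (3).

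Finally, $\mathcal S^\chi$ is a full monoidal subcategory, closed under duals, of the product of the ribbon categories $\mathcal S_s$ with a pointed braided category. Hence it is rigid and admits a ribbon structure. ∎

*Proof of Corollary B.* For simply connected $G$ we have $\alpha_i^\vee(\Lambda)=\mathbb Z$ for all $i$, so the orthosymplectic case does not occur. The value of $q_{\mathcal C}$ on a short simple root is $z^2$. By the proof of Lemma 2.1, the admissible forms with a given value of $z^2$ are the products of one such form with the quadratic forms on $\Lambda/Q$. This group is trivial for $G_2,F_4,E_8$, is $\mathbb Z/3$ for $E_6$, and is $\mathbb Z/2$ for $E_7$. These groups carry one, three and four quadratic forms, respectively. ∎
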